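# The one-dimensional Riesz gas with $-1<s<0$ never melts

Claude

*Autonomous unpublished manuscript*

**Abstract.** The one-dimensional Riesz gas with potential $-|x|^{-s}$, $-1<s<0$, has been conjectured to pass from a crystal to a quasi-solid and then to a fluid as the temperature rises. We prove that it has no phase transition. At every temperature, the periodic and free-boundary gases converge to the same ergodic point process. The free energy and all correlation functions are real-analytic in the temperature. The pair correlation is asymptotically periodic, and each Bragg peak is present at all temperatures outside a discrete set.

## 1. Introduction

Fix $s\in(-1,0)$, and put $\alpha=-s$ and $g(x)=-|x|^\alpha$. Let $g_N$ be the mean-zero $N$-periodic function with Fourier coefficients $\hat g(k)/N$ for $k\in\frac{2\pi}N\mathbb Z\setminus\{0\}$. It satisfies $g_N''=\sum_\ell g''(\cdot+\ell N)$. For a configuration $\xi$ of $N$ points in $[0,N]$, set $\nu=\xi-1_{[0,N]}dx$ and
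$$H^{\rm per}=\tfrac12\iint g_N(x-y)\,\nu(dx)\nu(dy),\qquad H^{\rm free}=\tfrac12\iint g(x-y)\,\nu(dx)\nu(dy).$$
The Gibbs measures $\mu_N^{\rm per}$ and $\mu_N^{\rm free}$ have density $e^{-\beta H}/Z_N$ with respect to $N$ independent uniform points. We view the first as a stationary process on $\mathbb R$ by periodic extension. For the second, as in [DD], we tile $\mathbb R$ with independent copies and apply a uniform shift.

### Previous results

The Coulomb case $s=-1$ is solvable by a transfer operator and is a crystal at every temperature [K, AM]. For $-1<s<0$, Lewin [Lew] asked for the melting curve. Lelotte [Lel] found numerical evidence for two transitions: from a crystal to a quasi-solid of Berezinskii–Kosterlitz–Thouless type, and from there to a fluid.

Dereudre and Digneaux [DD] proved that a process at finite $L^1$ transport distance from the lattice is number-rigid and has a cyclic factor (see also [AGL]). They applied this to $-2<s\le-1$. For $-1<s<0$ they conjectured that the distance is finite only at low temperature [DD, Conjecture 2.8].

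The strongest result we know of in this range is due to Pei [Pei]. For the periodic gas, particle displacements have variance at most $C/\beta$. Consequently every subsequential limit is a perturbed lattice, and it has a Bragg peak when $\beta$ is large. That work leaves open the existence of the limit and its equality with the free-boundary limit. It does not address regularity in $\beta$ or Bragg peaks at high temperature.

For $0<s<1$, convergence of the periodic gas is due to Boursier [B]. The classical analyticity theorems in one dimension, such as [CO], require interactions with a finite first moment, whereas $g$ grows at infinity.

### The new result

**Theorem.** Let $-1<s<0$.

**(A) Uniqueness.** For every $\beta>0$, both $\mu_N^{\rm per}$ and $\mu_N^{\rm free}$ converge weakly as $N\to\infty$ to the same ergodic point process $\mathsf P_\beta$. In both cases $-N^{-1}\log Z_N$ has the same limit $f(\beta)$.

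**(B) No phase transition.** The following are real-analytic in $\beta\in(0,\infty)$: the free energy $f$, the expectation under $\mathsf P_\beta$ of every bounded measurable local observable, and every correlation function $\rho_k(x_1,\dots,x_k)$.

**(C) Bragg peaks.** There are real-analytic functions $I_p(\beta)\ge0$, summable over $p\in\mathbb Z$, such that
$$\rho_2(0,x)-\sum_{p\in\mathbb Z}I_p(\beta)e^{2\pi ipx}\longrightarrow0\qquad(x\to\infty).$$
Each $I_p$ is positive for large $\beta$, and its zeros have no accumulation point in $(0,\infty)$.

Thus no interval of temperatures is fluid or quasi-solid, and there is no transition even of infinite order. Moreover, (A) identifies the gases of [DD] with the perturbed lattices of [Pei], so Conjecture 2.8 of [DD] is false. By [DD, Theorem 2.1], $\mathsf P_\beta$ is number-rigid and has a cyclic factor for every $\beta$. We do not exclude isolated zeros of $I_p$.

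### Method

We represent the interaction by a bath of oscillators, as in [CL]. This gives a positivity-preserving, non-self-adjoint transfer semigroup with arbitrarily slow modes. The main new step is Section 4, which bounds the normalized semigroup uniformly in an infrared cutoff, at every temperature, and gives a spectral gap proportional to the cutoff. We then remove the cutoff at complex temperature by Pizzo's scale-by-scale iteration [Pi, BFP]. The dressing transformation and the use of pull-through formulas for compactness also come from non-relativistic QED; see [GLL].

## 2. The transfer semigroup

### 2.1. Splitting the potential

We have $g(x)=\int_0^\infty(e^{-\lambda|x|}-1)\chi(d\lambda)$, where $\chi(d\lambda)=\frac{\alpha}{\Gamma(1-\alpha)}\lambda^{-1-\alpha}d\lambda$. Hence $\hat g(k)=\sigma(k)/k^2+\hat g_>(k)$ for $k\neq0$, where
$$\sigma(k)=\int_0^1\frac{2\lambda k^2}{k^2+\lambda^2}\chi(d\lambda),\qquad g_>(x)=\int_1^\infty e^{-\lambda|x|}\chi(d\lambda).$$
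Put $m=\sigma(\infty)<\infty$. As a function of $k^2$, $\sigma$ is a complete Bernstein function, so $1/\sigma$ is a Stieltjes function [SSV, Theorem 7.3]. It is analytic for $k^2<-1$, and it is $O(|k|^{\alpha-1})$ at $0$. Therefore
$$\frac1{\sigma(k)}=\frac1m+\int_{(0,1]}\frac{2\lambda}{k^2+\lambda^2}\kappa(d\lambda),\qquad \kappa((0,\delta])\le C\delta^\alpha, \tag{1}$$
for a positive measure $\kappa$. To get the bound, take $k=\delta$, restrict the integral to $(\delta/2,\delta]$, and sum dyadically. Extend $\kappa$ to a finite measure on $(0,\infty)$ by setting $\kappa=\chi$ on $(1,\infty)$.

Write $\beta=\theta^\alpha$, so that $\beta g(x)=g(\theta x)$. The *height* of a configuration is
$$h(x)=h(0)+x-\xi((0,x]).$$
On the circle, $\beta H^{\rm per}+cN/\theta=W$ for a constant $c=c(\alpha)$, where
$$W=\frac1{2N}\sum_{k\ne0}\theta\sigma(k/\theta)|\hat h(k)|^2+\frac12\sum_{x,y\in\xi}\sum_{\ell\in\mathbb Z}g_>\big(\theta(x-y+\ell N)\big). \tag{2}$$

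### 2.2. Finitely many modes

Let $\delta_n=2^{-n}$, and choose $1<\Lambda_n\uparrow\infty$ with $\kappa((\Lambda_n,\infty))\le\delta_n^4$. Partition $(\delta_n,\Lambda_n]$ into finitely many cells $(\lambda_i',\lambda_i]$ with $\lambda_i\le(1+\delta_n^2)\lambda_i'$. We require that $1$ and all endpoints of level $n-1$ be endpoints of level $n$.

Let $\kappa_i$ be the mass of cell $i$, and discard null cells. Put $(v_i,w_i)=(\kappa_i^{1/2},0)$ if $\lambda_i\le1$, and $(v_i,w_i)=(0,\kappa_i^{1/2})$ otherwise. Replacing $\kappa$ by $\sum_i\kappa_i\delta_{\lambda_i}$ in (1) and in $g_>$ defines $\sigma_n$ and $g_{>,n}$. Then (2) defines an energy $W_n$, with Gibbs measure $\mu_N^{(n)}$ and partition function $Z_N^{(n)}$.

Let $d$ be the number of cells and $\mathscr H_n=L^2(\mathbb R\times\mathbb R^d,dh\,dX)$. Define
$$a_i=\partial_{X_i}+\tfrac12X_i,\qquad B=\sum_i\lambda_ia_i^*a_i,\qquad A=B+\tfrac m2(h-v\cdot X)^2,$$
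$$D=\partial_h,\qquad (Jf)(h,X)=f(h-1,X+2w),\qquad L_n=\theta A-D+1-J.$$
Put $S_n(t)=e^{-tL_n}$ and $G_n=(L_n+1)^{-1}$. We often omit the index $n$.

For real $\theta>0$, the Feynman–Kac formula and the expansion in powers of $J$ give
$$(S(t)f)(h,X)=\mathbb E\int C_t\,e^{-\mathcal S(X,X')}f(h(t),X')\,dX'. \tag{3}$$
Here $\mathbb E$ averages over a unit Poisson process $\xi$ on $[0,t]$, and $h(\cdot)$ is its height started at $h$. The action $\mathcal S(X,X')$ is the minimum of
$$\int_0^t\Big[\frac1\theta\sum_i\frac{\dot X_i^2}{4\lambda_i}+\theta\Big(\sum_i\frac{\lambda_iX_i^2}4+\frac m2(h-v\cdot X)^2\Big)\Big]dx \tag{4}$$
over paths from $X$ to $X'$ that jump by $2w$ at the points of $\xi$ and are otherwise absolutely continuous.

The function $\mathcal S$ is a nonnegative polynomial of degree two in $(X,X')$. Its homogeneous quadratic part $q$ and the constant $C_t$ do not depend on $(h,\xi)$. Indeed, $C_te^{-q}$ is the Mehler kernel of $e^{-t\theta A^0}$, where $A^0\ge0$ is the operator $A$ at $h=0$. Completing the square gives the following fact.

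**(★)** *Let $p\ge0$ be a polynomial of degree two with quadratic part $q$. The operator with kernel $C_te^{-p}$ equals $e^{-\min p}e^{-t\theta A^0}$, composed on each side with a translation. In particular it is a contraction.*

**Lemma 1.** For $\operatorname{Re}\theta>0$, the operator $L_n$ on $\mathcal D(A)\cap\mathcal D(D)$ is maximal accretive. Its resolvent is compact and holomorphic in $\theta$, and
$$\|Au\|+\|Du\|\le C\|(L_n+1)u\|. \tag{5}$$
The same estimate holds for $L_n^*$. The constant depends only on $m$ and on a compact set containing $\theta$.

*Proof.* For a Schwartz function $u$, taking the real part of $\langle u,(L+1)u\rangle$ gives $\|u\|+\|A^{1/2}u\|\le C\|(L+1)u\|$. Since $[D,A]=m(h-v\cdot X)$, we have $|\operatorname{Re}\langle Au,Du\rangle|\le C\|A^{1/2}u\|\|u\|$. Hence
$$\|(\theta A-D)u\|^2\ge|\theta|^2\|Au\|^2+\|Du\|^2-2|\operatorname{Im}\theta|\,\|Au\|\|Du\|-C\|A^{1/2}u\|\|u\|.$$
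As $|\operatorname{Im}\theta|<|\theta|$ and $J$ is unitary, (5) follows.

For real $\theta$, the explicit semigroup $e^{-t(\theta A-D)}$ preserves Schwartz space, which is therefore a core. Estimate (5) identifies the domain, and the continuity method extends maximal accretivity to complex $\theta$. The domain is independent of $\theta$ and compactly embedded in $\mathscr H_n$. ∎

### 2.3. Perron–Frobenius theory at fixed $n$

Let $\theta>0$. Decompose $\mathscr H_n$ into the fibres $\ell^2(x+\mathbb Z)\otimes L^2(\mathbb R^d)$, $x\in\mathbb R/\mathbb Z$. Then $S(t)$ acts by maps $S(x,x+t)$ from fibre $x+t$ to fibre $x$.

The map $S(x,x+1)$ is trace class by (★), because $\min\mathcal S\ge c_n\int h^2$. Its kernel between heights $h$ and $h'$ is strictly positive whenever $h'\le h+1$, so it is irreducible and aperiodic. By the Perron–Frobenius–Jentzsch theorem it has a simple, strictly dominant eigenvalue $e^{-E_n}$. This eigenvalue is independent of $x$, by cyclic permutation of the factors in $S(x,y)S(y,x+1)$.

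Put $T_n(t)=e^{tE_n}S_n(t)$. It follows that
$$M_n:=\sup_{x\le y}\|T_n(x,y)\|<\infty.$$
The fibre eigenvectors assemble into positive unit vectors $r_n,l_n\in\mathscr H_n$ with $T_n(t)r_n=r_n$ and $T_n(t)^*l_n=l_n$. The reflection $\Theta:(h,X)\mapsto(-h,-X)$ satisfies $\Theta L\Theta=L^*$, so $l_n=\Theta r_n$. Let $P_n=\langle l_n,\cdot\rangle r_n/\langle l_n,r_n\rangle$.

Now compute $\int_0^1\operatorname{Tr}S(x,x+N)\,dx$ from (3). Only configurations with exactly $N$ points contribute. Minimizing (4) over periodic paths, one Fourier mode at a time, gives $W_n(\xi)+\frac N2\theta\sigma_n(0)\bar h^2$, where $\bar h$ is the mean height. Integrating over $\bar h$, we find
$$\int_0^1\operatorname{Tr}S(x,x+N)\,dx=\operatorname{Tr}e^{-N\theta A^0}\cdot\frac{e^{-N}N^N}{N!}\Big(\frac{2\pi}{N\theta\sigma_n(0)}\Big)^{1/2}Z_N^{(n)}.$$
Let $e_n=\inf\operatorname{spec}A^0$. It lies in $[0,\frac m2|v|^2]$ and does not depend on $\theta$. We obtain
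$$-N^{-1}\log Z_N^{(n)}\to E_n-\theta e_n. \tag{6}$$
Restricting to configurations with one point in each unit cell gives $Z_N^{(n)}\ge e^{-CN}$, uniformly in $n$. Hence $0\le E_n\le C$.

For a bounded function $F$ of $\xi|_{[0,t]}$, let $T_n[F]$ denote $T_n(t)$ with $F$ inserted in its expansion in powers of $J$. The same trace computation shows that $\mu_N^{(n)}$ converges, as $N\to\infty$, to the process $\mathsf P^{(n)}$ given by
$$\mathsf E^{(n)}F=\operatorname{Tr}(P_nT_n[F]). \tag{7}$$

### 2.4. Infinitely many modes

Let $\mathcal F$ be the Fock space over $L^2(\kappa)$, realized as $L^2$ of an isonormal Gaussian process, and let $\mathscr H=L^2(\mathbb R)\otimes\mathcal F$. Let $\mathfrak h_n\subset L^2(\kappa)$ be the span of the indicators of the level-$n$ cells. Dividing by the ground state of $B$ identifies $\mathscr H_n$ with $L^2(\mathbb R)\otimes\mathcal F(\mathfrak h_n)\subset\mathscr H$. Denote the orthogonal projection onto this subspace by $\Pi_n$.

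In this picture, for real $\theta$,
$$e^{-t(\theta A-D)}f(h,X)=\mathbb E_X\Big[e^{-\frac{\theta m}2\int_0^t(h+x-v\cdot X(x))^2dx}f(h+t,X(t))\Big].$$
Here $v=1_{(\delta_n,1]}$, and $X(\cdot)$ is the Ornstein–Uhlenbeck process with rate $\theta\lambda_i$ on cell $i$. Giving it rate $\theta\lambda$ outside the cells extends the formula to $\mathscr H$.

The formula also makes sense for $n=\infty$, with $v=1_{(0,1]}$ and rate $\theta\lambda$ everywhere. In that case $J$ is the shift in $h$ times the unitary Cameron–Martin shift by $2\cdot1_{(1,\infty)}$. The expansion in $J$ then defines $S_\infty(t)$, and we put $G_\infty=\int_0^\infty e^{-t}S_\infty(t)dt$.

Drive all these processes by the same noise. Dominated convergence on bounded continuous cylinder functions shows that $S_n(t)\to S_\infty(t)$ strongly, term by term in the expansion. Hence $G_n\to G_\infty$ strongly.

The Ornstein–Uhlenbeck semigroup is positivity improving [RS, Theorem XIII.44]. So is each block of $S_\infty(t)$ between heights $h$ and $h+t-j$, for $j\ge0$. Consequently $G_\infty$ is positivity improving on $\mathscr H$.

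## 3. Adding slow modes

Fix $n<n'$ and work in $\mathscr H_{n'}=\mathscr H_n\otimes\mathcal F(\mathfrak h_{n'}\ominus\mathfrak h_n)$. Let $v'$ and $w'$ be the parts of the couplings supported outside $(\delta_n,\Lambda_n]$.

Define $\tilde L$ from $L_{n'}$ by deleting $v'$ and $w'$, and by restoring the level-$n$ frequencies on $(\delta_n,\Lambda_n]$. Then
$$\tilde L=L_n+\theta B_\perp,$$
where $B_\perp$ is the free energy operator of the second tensor factor. Its spectrum lies in $\{0\}\cup[\delta_{n'},\infty)$, and its kernel is the vacuum.

Define the unitary $U=U_{n,n'}$ by $(Uf)(h,X)=f(h+v'\cdot X,X)$. Put
$$L'=UL_{n'}U^{-1},\qquad G'=(L'+1)^{-1},\qquad \tilde G=(\tilde L+1)^{-1}.$$

**Lemma 2.** Locally uniformly in $\operatorname{Re}\theta>0$, and uniformly in $n<n'$,
$$\|(G'-\tilde G)f\|\le C\delta_n^{(1+\alpha)/2}\,\big\|(\delta_n+B_\perp\wedge1)^{1/2}f\big\|.$$

*Proof.* Write $\delta=\delta_n$. Conjugation by $U$ fixes $D$ and $J$, removes $v'$ from the potential, and replaces $a_i$ by $a_i-v_i'D$.

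Let $u=\tilde Gf$ and $\phi=G'^*f'$ with $\|f'\|=1$. Then $\langle f',(\tilde G-G')f\rangle=\langle\phi,(L'-\tilde L)u\rangle$ in the sense of forms. By Lemma 1,
$$\|D\phi\|+\|B^{1/2}\phi\|\le C,\qquad\|Du\|+\|B^{1/2}u\|\le C\|f\|.$$
The frequencies change by a relative amount at most $\delta^2$, and $|w'|\le\delta^2$. The corresponding terms therefore contribute at most $C\delta^2\|f\|$.

The remaining term is $\theta$ times
$$\Big\langle D\phi,\ \sum_i\lambda_iv_i'(a_i^*-a_i)u+\sum_i\lambda_iv_i'^2\,Du\Big\rangle.$$
By (1), $\sum\lambda_iv_i'^2\le C\delta^{1+\alpha}$ and $\sum\lambda_i^2v_i'^2\le C\delta^{2+\alpha}$. The usual bounds for creation and annihilation operators show that this term is at most
$$C\delta^{(1+\alpha)/2}\|B_\perp^{1/2}u\|+C\delta^{1+\alpha/2}\|f\|.$$
Finally, accretivity gives $\|\tilde G\|\le(1+e\operatorname{Re}\theta)^{-1}$ on the subspace $\{B_\perp=e\}$. Thus $\|B_\perp^{1/2}u\|\le C\|(B_\perp\wedge1)^{1/2}f\|$. ∎

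## 4. Uniform bounds at real temperature

In this section $\theta>0$ is fixed. Constants do not depend on $n$.

A direct estimate of the integral in the next lemma would involve two norms of $T$. Positivity allows us to use only one.

**Lemma 3.** Let $f\ge0$, $M_f=\sup_x\|T(x)f\|$ and $V\in\{D,J\}$. For $0<\tau\le t$,
$$\Big\|\int_0^\tau T(x)VT(t-x)Gf\,dx\Big\|\le CM_f\,\tau\log(2+\tau).$$

*Proof.* For $\tau\le1$ this follows from (5). Let $\tau\ge1$, and let $\varphi=1$ on $[0,\tau/2]$ and $\varphi=-1$ on $(\tau/2,\tau]$. We claim that for $u\ge0$ in the domain of $L$,
$$\Big\|\int_0^\tau\varphi(x)T(x)DT(\tau-x)u\,dx\Big\|+\Big\|\int_0^\tau T(x)JT(\tau-x)u\,dx\Big\|\le C\tau\|T(\tau)u\|+C\|u\|. \tag{8}$$

Consider the evolution on $[0,\tau]$ with generator
$$L+\epsilon\varphi(x)(L+D)=(1+\epsilon\varphi(x))(\theta A+1-J)-D.$$
Since $\int\varphi=0$, its derivative at $\epsilon=0$ is $-\int\varphi(x)S(x)DS(\tau-x)dx$.

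This evolution is also given by (3), with Poisson intensity $1+\epsilon\varphi$ and with $\theta$ replaced by $\theta(1+\epsilon\varphi)$ in (4). Call the new action $\mathcal S^\epsilon$. Again because $\int\varphi=0$, neither $C_\tau$ nor $q$ depends on $\epsilon$. Hence $\dot{\mathcal S}=\partial_\epsilon\mathcal S^\epsilon|_{\epsilon=0}$ is *affine* in $(X,X')$.

From (4), $(1-|\epsilon|)\mathcal S\le\mathcal S^\epsilon\le\mathcal S/(1-|\epsilon|)$. This justifies differentiating (3), and it gives $|\dot{\mathcal S}|\le\mathcal S$. So $\mathcal S\pm\dot{\mathcal S}$ are nonnegative polynomials with quadratic part $q$, and (★) applies to both.

It follows that each operator in (8) is obtained from $T(\tau)$ by inserting in (3) a factor of modulus at most $\Xi=|\dot{\mathcal S}|+\xi([0,\tau])$. For any $K>0$,
$$\Xi\le K\tau+e^{-K\tau}e^{\xi([0,\tau])}\big(e^{\dot{\mathcal S}}+e^{-\dot{\mathcal S}}\big).$$
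Since $u\ge0$, the first term contributes $K\tau\|T(\tau)u\|$. By (★), the second contributes at most $2e^{(E_n-K+e-1)\tau}\|u\|$. Taking $K=\sup_nE_n+2$ proves (8).

Apply (8) to $u=T(t-\tau)Gf$. This proves the lemma for $V=J$. For $V=D$, it shows that the averages of $T(x)DT(t-x)Gf$ over $[0,\tau]$ and over $[0,\tau/2]$ differ by at most $CM_f$. Halve $\tau$ until it is at most $1$. ∎

**Lemma 4.** The sequence $(r_n)$ is precompact in $\mathscr H$. For fixed $c>0$, so is any sequence of unit vectors $u=u_n\ge0$ for which there are $t\ge1$ and a unit vector $f\ge0$ with
$$T(t)Gf=\mu u,\qquad (T(t)G)^*u=\mu f,\qquad\mu=\|T(t)G\|\ge cM_n. \tag{9}$$

*Proof.* Consider (9) first. We have $\|(L+1)u\|\le1/c$, so $\|Au\|+\|Du\|\le C$.

Put $b_i=a_i+v_iD$ and $V_i=\theta\lambda_iv_iD-w_iJ$. The relations $[b_i,A]=\lambda_ia_i$ and $[b_i,J]=-w_iJ$ give
$$b_iL=(L+\theta\lambda_i)b_i-V_i.$$
Define $K_\lambda=\mu^{-1}e^{-\theta\lambda t}T(t)(L+1+\theta\lambda)^{-1}$. Duhamel's formula yields
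$$b_iu=K_{\lambda_i}b_if+K_{\lambda_i}V_iGf+\mu^{-1}\int_0^te^{-\theta\lambda_ix}T(x)V_iT(t-x)Gf\,dx. \tag{10}$$

For $\operatorname{Re}\lambda>0$, positivity gives $|(L+1+\theta\lambda)^{-1}\phi|\le G|\phi|$. Hence $\|K_\lambda\|\le e^{-\theta t\operatorname{Re}\lambda}$. By Cauchy's estimates, $K_\lambda$ is locally Lipschitz in $\lambda>0$, uniformly in $n$ and $t$.

Write the last two terms of (10) as $\kappa_i^{1/2}y(\lambda_i)$, where $y(\lambda)$ is defined by the same expression on each of the ranges $(0,1]$ and $(1,\infty)$. Integrating by parts in $x$ and using Lemma 3 with $M_f\le\mu/c$, we get
$$\|y(\lambda)\|\le C\min(1,\lambda t)\log(2+1/\lambda).$$
The same integration by parts shows that $y$ is uniformly locally Lipschitz on each range.

By the symmetry $\Theta$, we also have $b_if=K_{\lambda_i}^*b_iu+\kappa_i^{1/2}y'(\lambda_i)$, with the same bounds on $y'$. Solving the two equations gives
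$$b_iu=\kappa_i^{1/2}Y(\lambda_i),\qquad Y(\lambda)=(1-K_\lambda K_\lambda^*)^{-1}\big(y(\lambda)+K_\lambda y'(\lambda)\big).$$
The inverse has norm at most $C/\min(1,\lambda t)$. So $\|Y(\lambda)\|\le C\log(2+1/\lambda)$, and $Y$ is uniformly Lipschitz on $[1/R,1]$ and on $(1,R]$ for each $R$.

For $u=r_n$, the commutation relation gives $b_ir_n=\int_0^\infty e^{-\theta\lambda_ix}T(x)V_ir_n\,dx$. Lemma 3 applies with $M_{r_n}=1$ and gives the same conclusions.

In both cases, consider the step function $\mathsf au\in L^2(\kappa;\mathscr H)$ whose value on cell $i$ is
$$\kappa_i^{-1/2}a_iu=Y(\lambda_i)-1_{\lambda_i\le1}Du.$$
It is dominated by $C\log(2+1/\lambda)$, which lies in $L^2(\kappa)$ by (1). On each level-$j$ cell inside $[1/R,R]$ it oscillates by at most $C_R\delta_j^2$. Its distance to $\mathfrak h_j\otimes\mathscr H$ therefore tends to $0$ as $j\to\infty$, uniformly in $n$.

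The square of that distance is the expected number of bosons in $\mathfrak h_j^\perp$, which bounds $\|(1-\Pi_j)u\|^2$. Moreover $\sum_i\|a_iu\|^2$, $\|Du\|$ and $\|hu\|\le\|(h-v\cdot X)u\|+\|v\cdot Xu\|$ are bounded. By Rellich's theorem, $(\Pi_ju_n)_n$ is precompact for each $j$. Hence $(u_n)$ is precompact. ∎

Any limit point $(E,r)$ of $(E_n,r_n)$ satisfies $(1+E)G_\infty r=r$. Therefore $r>0$ almost everywhere, and $l=\Theta r>0$ is an eigenvector of $G_\infty^*$. Pairing with $l$ shows that $E$ is the same for all limit points.

If a real $u$ satisfies $(1+E)G_\infty u=u$, then $(1+E)G_\infty|u|\ge|u|$, and pairing with $l$ forces equality. Since $G_\infty$ is positivity improving, $u$ has constant sign. So the eigenspace is $\mathbb Cr$. We conclude that
$$E_n\to E,\qquad r_n\to r,\qquad l_n\to l,\qquad P_n\to P,\qquad\langle l,r\rangle>0. \tag{11}$$

**Proposition 5.** $M:=\sup_nM_n<\infty$.

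*Proof.* Suppose $M_n\to\infty$ along a subsequence. Choose $x,z$ and nonnegative unit fibre vectors $\phi,\phi'$ with $\langle\phi',T(x,z)\phi\rangle\ge M_n/2$. For large $n$ we have $z-x\ge3$.

Define $\Phi,\Phi'\in\mathscr H_n$ fibrewise by
$$\Phi_y=T(y,z)\phi\quad(z-1<y\le z),\qquad\Phi'_y=T(x,y)^*\phi'\quad(x\le y<x+1).$$
Their norms are at most $C$. With $t=z-x-2$, positivity gives
$$\langle\phi',T(x,z)\phi\rangle\le\int_0^2\langle\Phi',T(t+\tau)\Phi\rangle d\tau\le C\langle\Phi',T(t)G\Phi\rangle.$$
Thus $\mu=\|T(t)G\|\ge cM_n$. The operator $T(t)G$ is compact and positivity preserving, so it has nonnegative singular vectors satisfying (9).

By Lemma 4, $u_n\to u$ along a further subsequence, with $u\ge0$ and $\|u\|=1$. Hence $\langle l,u\rangle>0$. But
$$\langle l_n,u_n\rangle=\mu^{-1}\langle l_n,T(t)Gf\rangle\le\mu^{-1}\to0,$$
a contradiction. ∎

In particular,
$$\|(L_n-E_n-z)^{-1}\|\le M/|\operatorname{Re}z|\qquad(\operatorname{Re}z<0). \tag{12}$$

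**Proposition 6.** There is $c>0$ such that, for large $n$, $\|(L_n-E_n)u\|\ge c\delta_n\|u\|$ for all $u\perp l_n$ in the domain of $L_n$.

*Proof.* We apply Section 3 to pairs $j<n$. First,
$$\Big(\frac1{1+E_n}-\frac1{1+E_j}\Big)\langle U_{j,n}l_n,r_j\rangle=\langle U_{j,n}l_n,(G'-\tilde G)r_j\rangle.$$
As $j\to\infty$, the inner product on the left tends to $\langle l,r\rangle>0$. Since $B_\perp r_j=0$, Lemma 2 gives $|E_n-E_j|\le C\delta_j^{1+\alpha/2}$ for large $j$.

Suppose that, along a subsequence, unit vectors $u_n\perp l_n$ satisfy $\|(L_n-E_n)u_n\|=o(\delta_n)$. Put $u'=U_{j,n}u_n$ and $x=\|(B_\perp\wedge1)u'\|$. Then $(1-(1+E_n)G')u'=o(\delta_n)$.

On $\{B_\perp=e\}$ with $e>0$, the inverse of $1-(1+E_j)\tilde G$ is $1+(1+E_j)(L_j-E_j+\theta e)^{-1}$. By (12), its norm is at most $C/(e\wedge1)$. Using Lemma 2 and the bound on $E_n-E_j$, we get
$$x\le C\|(1-(1+E_j)\tilde G)u'\|\le C\delta_j^{(1+\alpha)/2}(\delta_j+x)^{1/2}+o(\delta_n).$$
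Hence $x\le C\delta_j^{1+\alpha/2}+o(\delta_n)$, uniformly in large $j<n$.

Let $\Omega_j$ be the vacuum projection of the modes $\mathfrak h_{j+1}\ominus\mathfrak h_j$. These modes are supported on frequencies above $\delta_{j+1}$, so
$$\|(1-\Omega_j)U_{j,n}u_n\|\le x/\delta_{j+1}\le C\delta_j^{\alpha/2}+o(\delta_n)/\delta_j.$$
For $k\le j$ we have $U_{k,n}=U_{k,j}U_{j,n}$, and $U_{k,j}$ commutes with $\Omega_j$. Summing over $k\le j<n$ gives
$$\|(1-\Pi_k)U_{k,n}u_n\|\le C\delta_k^{\alpha/2}+o(1).$$
Another application of Lemma 2 yields
$$U_{k,n}u_n=(1+E_n)G_k\Pi_kU_{k,n}u_n+O(\delta_k^{\alpha/2})+o(1).$$

Now $G_k$ is compact, $U_{k,n}^{-1}$ converges strongly as $n\to\infty$, and $k$ is arbitrarily large. So $(u_n)$ is precompact. A limit point is a unit vector in the eigenspace $\mathbb Cr$ and is orthogonal to $l$. This contradicts (11). ∎

## 5. Complex temperature

**Proposition 7.** Every $\theta_0>0$ is the centre of a disc $\mathcal O$ on which $E_n$ and $P_n$ extend holomorphically for all large $n$, with bounds uniform in $n$.

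*Proof.* Let $\mathcal C$ be the closed cone $\{|\arg(-z)|\le\pi/4\}$. For a small $c>0$, put $\eta_n=c\delta_n$ and
$$\Sigma_n=\{z:\operatorname{dist}(z,\mathcal C)\le\eta_n\}.$$
We show by induction that $L_n$ has an algebraically simple eigenvalue $E_n(\theta)$, holomorphic on $\mathcal O$, such that
$$\|(L_n-E_n-z)^{-1}\|\le K_n/|z|\qquad(z\in\Sigma_n\setminus\{0\}), \tag{13}$$
with $E_n$ and $K_n$ bounded. We take $K_n\ge4$. For $|z|$ larger than a fixed constant, (13) then follows from accretivity, so only bounded $z$ need to be considered.

*The initial scale.* At $\theta=\theta_0$, the splitting $\mathscr H_n=\mathbb Cr_n\oplus l_n^\perp$ is invariant, and its projections are bounded by (11). Proposition 6 and compactness of the resolvent give (13) for $|z|\le10\eta_n$ if $c$ is small. The other points of $\Sigma_n$ satisfy $\operatorname{Re}z\le-|z|/2$, so (12) applies to them.

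Thus (13) holds at $\theta_0$ with a constant $K$ independent of large $n$. For any such $n=n_0$, ordinary analytic perturbation theory extends it to a disc $\mathcal O$, with $K_{n_0}=2K$. We may assume that $|\arg\theta|\le\pi/4$ and $c\le|\theta|/8$ on $\mathcal O$.

*The inductive step.* Assume (13) with $K_n\le4K$, and use Section 3 with $n'=n+1$. Constants below do not depend on $n_0$. Put $\epsilon_n=\delta_n^{\alpha/2}$.

For $z\in\Sigma_n$ and $e\ge\delta_{n+1}$, we have $z-\theta e\in\Sigma_n$ and
$$|z-\theta e|^2\ge|z|^2+|\theta e|^2-2\eta_n|\theta e|\ge|z|^2+\tfrac12|\theta e|^2.$$
Hence $\tilde R=(\tilde L-E_n-z)^{-1}$ has norm at most $K_n/|z|$, and norm at most $C/(|z|+e)$ on $\{B_\perp=e\}$.

Put $\zeta=1+E_n+z$ and $Q=(G'-\tilde G)(1+\zeta\tilde R)$. For $|z|\ge\eta_n/8$, Lemma 2 gives
$$\|Q\|\le C\delta_n^{(1+\alpha)/2}\sup_{e\ge0}(\delta_n+e\wedge1)^{1/2}\Big(1+\frac1{|z|+e}\Big)\le C\epsilon_n.$$
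Since $1+\zeta\tilde R=(1-\zeta\tilde G)^{-1}$, we obtain
$$R':=(L'-E_n-z)^{-1}=(\tilde R+Q)(1-\zeta Q)^{-1},\qquad\|R'-\tilde R\|\le C\epsilon_n/|z|.$$

Integrate $R'-\tilde R$ around the circle $|z|=\eta_n/8$. This shows that the Riesz projection of $L'$ has rank one. Call its eigenvalue $E_{n+1}$. Both the projection and the eigenvalue are holomorphic in $\theta$. Integrating $z(R'-\tilde R)$ gives $|E_{n+1}-E_n|\le C\epsilon_n\eta_n$.

Therefore (13) holds at level $n+1$ for $|z|\ge\eta_n/4$, with $K_{n+1}=(1+C\epsilon_n)K_n$. For smaller $z$ it follows from the maximum principle applied to $z(L_{n+1}-E_{n+1}-z)^{-1}$.

Since $\sum\epsilon_n<\infty$, we can choose $n_0$ so large that $K_n\le4K$ for all $n\ge n_0$, and then choose $\mathcal O$. The induction closes. The eigenprojections have norm at most $4K$ by (13).

It remains to identify $E_n(\theta)$ for real $\theta\in\mathcal O$. The identity $E_n(\bar\theta)=\overline{E_n(\theta)}$ holds near $\theta_0$, hence on $\mathcal O$. So $E_n(\theta)$ is real, and by (13) there is no smaller real eigenvalue. It is therefore the Perron–Frobenius eigenvalue. ∎

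## 6. Identification of the thermodynamic limit

By (11) and Section 2.4, the expectations (7) converge. So $\mathsf P^{(n)}\to\mathsf P_\beta$, where
$$\mathsf E_\beta F=\operatorname{Tr}(PT[F]),\qquad T(t)=e^{tE}S_\infty(t).$$
We now show that $\mathsf P_\beta$ is the limit of both Riesz gases.

### 6.1. A displacement bound

Root $\mu_N^{\rm per}$ at a uniformly chosen particle, and list the points of the periodic extension in order as $(Y_j)_{j\in\mathbb Z}$, with $Y_0=0$. We use the following result.

**Displacement bound** [Pei, Theorems 1.1 and 1.2]. *The rooted law is log-concave, $\mathbb EY_j=j$, and $\operatorname{Var}Y_j\le C_\alpha/\beta$ uniformly in $j$ and $N$. Every limit point of $\mu_N^{\rm per}$ has the form $\sum_j\delta_{j+U+q_j}$. Here $(q_j)$ is stationary, $\mathbb Eq_0^2\le C_\alpha/\beta$, and $U$ is independent of $(q_j)$ and uniform on $[0,1)$.*

We recall the argument for the variance. The Hessian of $H^{\rm per}$ is the Dirichlet form with conductances $g''(Y_{i+j}-Y_i)$, $j\ge1$. By log-concavity, the corresponding resistances have mean at most $Cj^{2-\alpha}$. The Brascamp–Lieb inequality and Thomson's principle then bound the variance by $C/\beta$ times an effective resistance for the conductances $j^{\alpha-2}$. The latter is at most $C\int_0^\pi k^{\alpha-1}dk$.

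Log-concavity also gives uniform exponential tails for $Y_j-j$, and $\mathbb P(Y_1\le y)\le Cy$. In particular, under the rooted law, the discrepancy $\xi(I)-|I|$ has all moments bounded uniformly in $N$ and in the interval $I$.

### 6.2. Small entropy implies closeness

Fix a metric for weak convergence of point processes.

**Lemma 8.** For every $\epsilon>0$ there is $\eta>0$ with the following property for all large $N$. The stationary processes associated with $\mu_N^{\rm per}$ and $\mu'$ are within distance $\epsilon$ if either

1. $\mu'$ is a rotation-invariant law of $N$ points and $\operatorname{Ent}(\mu'|\mu_N^{\rm per})\le\eta N$, or
2. $\mu'=\mu_N^{\rm free}$ and $\operatorname{Ent}(\mu_N^{\rm per}|\mu')\le\eta N$.

*Proof.* We use Maurey's argument [M]. Let $\mu\propto e^{-V}$ on a simplex, with $V$ continuous and convex, and set $c(x,x')=V(x)+V(x')-2V(\frac{x+x'}2)$. If $\phi(x)+\phi'(x')\le c(x,x')$, the Prékopa–Leindler inequality gives $\int e^\phi d\mu\int e^{\phi'}d\mu\le1$. The entropy inequality and Kantorovich duality then give, for any law $\tilde\mu$, a coupling with $\mathbb Ec\le\operatorname{Ent}(\tilde\mu|\mu)$.

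Apply this to the rooted periodic gas in case 1, and to the ordered free gas in case 2. In both cases the energy remains convex after the nearest-neighbour terms $-y_j^\alpha$ are removed.

Let $y_j$ be the cyclic gaps under $\mu_N^{\rm per}$, and let $y_j'$ be those under $\mu'$. The coupling satisfies
$$\mathbb E\sum_{j<N}(y_j-y_j')^2\max(y_j,y_j')^{\alpha-2}\le C\eta N.$$
We also have $\sum y_j=\sum y_j'=N$, $\mathbb E\sum y_j^2\le CN$ and $\mathbb Ey_N\le C$. By Cauchy–Schwarz,
$$\gamma:=\frac1N\mathbb E\sum_j|y_j-y_j'|=\frac2N\mathbb E\sum_j(y_j-y_j')_+\le C\sqrt\eta+C/N.$$

Choose a uniform origin in each configuration. With probability at least $1-\gamma$, the two origins can be placed in the gap with the same index, at the same distance from its left end. By Cauchy–Schwarz again, the total error in the $K$ gaps on either side, truncated at $1$, has mean at most $CK\sqrt\gamma$. Both processes have intensity one, so these gaps cover $[-R,R]$ with probability $1-O(R/K)$.

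Finally, tiling and periodic extension can be coupled to agree on $[-R,R]$ with probability $1-O(R/N)$. ∎

### 6.3. The periodic gas

From (1), $\sigma\le(1+\delta_n^2)\sigma_n$. Also $\sigma_n\to\sigma$ uniformly, because these functions are monotone and converge pointwise to a continuous function on $[0,\infty]$. Moreover
$$0\le g_>(x)-g_{>,n}(x)\le o(1)e^{-|x|/2}.$$
The periodized pair sum of $e^{-\theta|x|/2}$ is at most $C\sum_j\xi([j,j+1))^2\le CW_n$. Hence, with $o(1)\to0$ as $n\to\infty$ uniformly in $N$,
$$-o(1)\|h-\bar h\|_{L^2[0,N]}^2\le W-W_n\le o(1)W_n.$$

Under $\mu_N^{(n)}$ we have $\mathbb EW_n\le-\log Z_N^{(n)}\le CN$. Under $\mu_N^{\rm per}$ we have $\mathbb E\|h-\bar h\|^2\le CN$, by Section 6.1.

Let $\hat Z_N$ be the partition function of $W$. By Jensen's inequality, $\log(Z_N^{(n)}/\hat Z_N)$ lies between the expectations of $W-W_n$ under $\mu_N^{\rm per}$ and under $\mu_N^{(n)}$, in that order. Therefore
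$$|\log(Z_N^{(n)}/\hat Z_N)|+\operatorname{Ent}(\mu_N^{(n)}|\mu_N^{\rm per})\le o(1)N.$$
Let $N\to\infty$ and then $n\to\infty$. Lemma 8 gives $\mu_N^{\rm per}\to\mathsf P_\beta$. By (2) and (6), the free energy exists and has the form
$$f(\beta)=E(\theta)-c_1\theta-c_2/\theta, \tag{14}$$
where $c_1,c_2$ depend only on $\alpha$.

### 6.4. The free gas

The background potential $\int_0^N|x-y|^\alpha dy$ has second derivative at least $\alpha N^{\alpha-1}$ on $(0,N)$. The pair terms are convex on the ordered simplex. The Bakry–Émery logarithmic Sobolev inequality therefore gives, with $\Delta=H^{\rm per}-H^{\rm free}$,
$$\operatorname{Ent}(\mu_N^{\rm per}|\mu_N^{\rm free})\le CN^{1-\alpha}\,\mathbb E^{\rm per}\sum_i|\partial_{x_i}\Delta|^2.$$

The kernel of $\Delta$ is $k_N=g_N-g$, and $0\le k_N''(x)\le C(N-|x|)^{\alpha-2}$ on $(-N,N)$. For a particle at $x_i=t\le N/2$, integration by parts gives
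$$|\partial_{x_i}\Delta|\le C\int_0^N(t+z)^{\alpha-2}\,|\nu((N-z,N])|\,dz.$$
Given that particle, $\nu((N-z,N])$ is the discrepancy of the rooted gas in $(-t-z,-t]$. Its $L^2$ norm is at most $C\min(1,(t+z)^{(1-\alpha)/2})$. This follows from the moment bounds of Section 6.1, the bound $\mathbb P(|Y_{-1}|\le y)\le Cy$, and Hölder's inequality.

So the conditional $L^2$ norm of $\partial_{x_i}\Delta$ is at most $C\min(t^{\alpha-1},t^{(\alpha-1)/2})$. The other half of the interval is symmetric. Integrating over $t$ gives
$$\operatorname{Ent}(\mu_N^{\rm per}|\mu_N^{\rm free})\le CN^{1-\alpha}\Big(1+\int_1^Nt^{2\alpha-2}dt\Big)=o(N).$$
Lemma 8 now gives $\mu_N^{\rm free}\to\mathsf P_\beta$.

Two integrations by parts give $\mathbb E^{\rm per}|\Delta|\le C\iint k_N''(x-y)\,dx\,dy\le CN^\alpha$. Together with the entropy bound, this shows that the two free energies coincide.

## 7. End of the proof

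Section 6 proves (A), apart from ergodicity, which we obtain together with (C).

**Proof of (B).** From the expansion in $J$, the correlation functions are
$$\rho_k(x_1,\dots,x_k)=\operatorname{Tr}\big(PJ\,T(x_2-x_1)J\cdots T(x_k-x_{k-1})J\big),\qquad x_1\le\dots\le x_k.$$
Define also
$$\hat\varrho(p)=\operatorname{Tr}(Pe^{-2\pi iph}J).$$
These quantities, as well as $E$ and $\mathsf E_\beta F$, are limits of their level-$n$ versions for real $\theta$.

The operators $e^{-x(\theta A-D)}$ are contractions, holomorphic in $\operatorname{Re}\theta>0$, and $J$ is unitary. By Proposition 7, the level-$n$ versions are therefore holomorphic and uniformly bounded on $\mathcal O$. Vitali's theorem shows that their limits are holomorphic. Since $\theta=\beta^{1/\alpha}$, this and (14) prove (B). It also shows that $I_p=|\hat\varrho(p)|^2$ is real-analytic in $\beta$.

**Proof of (C) and of ergodicity.** The semigroup $F\mapsto r^{-1}T(t)(rF)$ defines a stationary Markov process $Z_t=(h(t),X(t))$ with invariant density proportional to $lr$. The jump times of $h$ have law $\mathsf P_\beta$.

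Let $V$ be the time-one transition operator. If $\|VF\|=\|F\|$ in $L^2(lr)$, then $F(Z_1)=VF(Z_0)$ almost surely. All blocks of $T(1)$ are positivity improving, so this forces $F$ to depend only on $h\bmod1$. The unitary part of $V$ therefore consists exactly of the functions of $h\bmod1$.

The powers of a Hilbert space contraction tend weakly to zero on the orthogonal complement of its unitary part [F]. Using strong continuity to pass to real times, we obtain
$$\langle\phi,T(t)\phi'\rangle-\frac1{\langle l,r\rangle}\int_0^1\langle\phi_x,r_x\rangle\langle l_{x+t},\phi'_{x+t}\rangle\,dx\longrightarrow0\qquad(t\to\infty) \tag{15}$$
whenever $\phi/l$ and $\phi'/r$ are bounded. Subscripts denote fibres. We have used that $\langle l_x,r_x\rangle$ is almost everywhere constant, by invariance of $l$ and $r$.

Invariance also shows that $\|l_x\|$ and $\|r_x\|$ are essentially bounded, and Proposition 5 gives $\|T(t)\|\le M$. So (15) extends by density to all $\phi,\phi'\in\mathscr H$. Averaging over $t$ shows that the time averages of $T(t)$ converge weakly to $P$. Hence $\mathsf P_\beta$ is ergodic.

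The bounded periodic function $\varrho(x)=\langle l_x,Jr_x\rangle/\langle l,r\rangle$ has Fourier coefficients $\hat\varrho(p)$. Taking $\phi=J^*l$ and $\phi'=Jr$ in (15) gives
$$\rho_2(0,t)=\int_0^1\varrho(x)\varrho(x+t)\,dx+o(1)=\sum_pI_pe^{2\pi ipt}+o(1).$$
Consequently $I_p=\lim_{R\to\infty}\mathsf E_\beta|A_R|^2$, where $A_R=R^{-1}\sum_{x\in\xi\cap[0,R]}e^{2\pi ipx}$.

In the representation of Section 6.1, stationarity gives $\mathbb E[e^{-2\pi ipU}A_R]=\mathbb Ee^{2\pi ipq_0}$. Hence
$$I_p(\beta)^{1/2}\ge\mathbb E\cos(2\pi pq_0)\ge1-2\pi^2p^2C_\alpha/\beta.$$
So $I_p$ is positive for large $\beta$. Being real-analytic on $(0,\infty)$, it has only isolated zeros there. ∎
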